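\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{times}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcounter{problemcounter}
\newcommand{\problem}[4]{\medskip\stepcounter{problemcounter}\noindent
\textbf{Problem \arabic{problemcounter}} (\textsc{#1}).\nopagebreak\par
\begin{tabular}{p{2.2cm}p{12cm}}
\textsc{Instance}: & #2\\ \textsc{Parameter}: & #3\\ \textsc{Question}: & #4
\end{tabular}\medskip}

\newcommand{\T}{\mathcal{T}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\tw}{\mathbf{tw}}
\newcommand{\pw}{\mathbf{pw}}
\newcommand{\cl}[1]{\langle #1\rangle}

\begin{document}

\title{Tight Complexity of Discrete Morse Theory on $3$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

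\begin{abstract}
The number of critical simplexes of an optimal Morse matching is hard to compute, and hard to approximate. The known reductions, however, produce complexes which are not manifolds.

We prove that it is NP-complete to decide whether a simplicial $3$-sphere has a Morse matching with only two critical simplexes. Equivalently, it is NP-complete to recognize collapsible $3$-balls, or locally constructible $3$-spheres. On $n$-tetrahedron triangulations of any fixed closed $3$-manifold, the optimum is NP-hard to approximate within a factor $n^{1-\varepsilon}$. Under the Exponential Time Hypothesis, such an approximation cannot be computed in time $2^{o(w\log w)}n^{O(1)}$, where $w$ is the treewidth of the dual graph. This matches the running time of the best exact algorithm. Finally, we solve maximum alternating cycle-free matching on arbitrary graphs of treewidth $w$ in time $2^{O(w\log w)}n$, where the best exponent known was quadratic in $w$.
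\end{abstract}

\noindent
{\bf Keywords}: discrete Morse theory, collapsibility, $3$-manifolds, NP-completeness, parameterized complexity, treewidth, alternating cycle-free matching

\section{Introduction}

Forman's discrete Morse theory~\cite{Forman} simplifies a complex by pairing its cells. The pairs form a \emph{Morse matching}, and the unpaired, or \emph{critical}, cells determine the homotopy type. A matching with as few critical cells as possible is called \emph{optimal}. Already on the $3$-sphere the optimum depends on the triangulation. It equals two exactly for the \emph{locally constructible} triangulations, and Benedetti and Ziegler~\cite{BZ} showed that there are others.

Burton, Lewiner, Paix\~ao and Spreer~\cite{BLPS} studied optimal matchings from the viewpoint of parameterized complexity, with $3$-manifolds as the principal application. They proved that erasability of $2$-complexes is $W[P]$-complete in the number of critical triangles, even for complexes in $\mathbb{R}^3$. They also found maximum alternating cycle-free matchings in bipartite graphs of treewidth $w$ in time $2^{O(w^2)}n$, and deduced the same bound for optimal Morse matchings on $3$-manifolds whose dual graph has treewidth $w$.

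Both directions have been pursued since. Bauer and Rathod~\cite{BR2} extended the $W[P]$-hardness to approximation. In dimension three, Tancer~\cite{Tancer} proved that collapsibility is NP-complete, building on Malgouyres and Franc\'es~\cite{MF}, and Bauer and Rathod~\cite{BR1} ruled out approximation within $n^{1-\varepsilon}$. Pat\'ak and Tancer~\cite{PT} showed that collapsibility remains hard for complexes in $\mathbb{R}^3$, and that the stronger property of shellability is hard for balls. Most recently, Philip and V{\aa}gset~\cite{PV} computed optimal Morse matchings in time $2^{O(w\log w)}n$, and proved that this is best possible for $2$-complexes under the Exponential Time Hypothesis (ETH).

All of these lower bounds for Morse matchings use complexes which are not manifolds. NP-hardness on $3$-manifolds is sometimes attributed, for instance in~\cite{BLPS}, to the reductions from erasability in~\cite{JP,LLT}. To our knowledge those reductions do not produce $3$-manifolds either, and they say nothing about a bounded number of critical simplexes. Simply thickening a hard complex does not help, because a matching may then tunnel through its walls.

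Our first main result (Theorem~\ref{thm:main} and its corollaries) settles the case of $3$-manifolds.
\begin{itemize}
\item It is NP-complete to decide whether a simplicial $3$-sphere has a Morse matching with two critical simplexes, and whether a simplicial $3$-ball is collapsible. So the problem is not merely $W[P]$-hard in its natural parameter: it is NP-hard for the smallest possible value.
\item On triangulations of any fixed closed $3$-manifold, approximation within $n^{1-\varepsilon}$ is NP-hard.
\item Under ETH, even this approximation is impossible in time $2^{o(w\log w)}n^{O(1)}$.
\end{itemize}
The main tool is a fixed triangulation of the tetrahedron which lets us prescribe edges of the spanning tree of a Morse matching (Theorem~\ref{thm:force}). This prevents tunnelling, and allows us to simulate circuits by Heegaard diagrams of the $3$-sphere. We do not treat manifolds of higher dimension.

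Our second main result (Theorem~\ref{thm:algo}) is a $2^{O(w\log w)}n$ algorithm for maximum alternating cycle-free matchings, also known as uniquely restricted matchings, in arbitrary graphs. The method of~\cite{PV} covers bipartite graphs only. For general graphs the best bound was $2^{O(w^2)}n^{O(1)}$, due to Chaudhary, Sau and Zehavi~\cite{CSZ}, and both papers ask whether it can be improved.

\section{Preliminaries}

\paragraph*{Triangulations}
A \emph{generalized triangulation} $\T$ consists of finitely many tetrahedra whose triangles are glued affinely in pairs to form a closed connected $3$-manifold, with no face identified with itself by a non-trivial symmetry. We write $V(\T)$ and $E(\T)$ for its vertices and edges. An edge may occur several times among the three \emph{sides} of a triangle, and we always count sides with multiplicity. The triangulation is \emph{simplicial} if it is a simplicial complex, as every second barycentric subdivision is.

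Graphs have \emph{nodes} and \emph{arcs}. The \emph{dual graph} $\Gamma(\T)$ has a node for each tetrahedron and an arc for each triangle. The \emph{spine} of a simplicial triangulation is the incidence graph of its edges and triangles.

\paragraph*{Morse matchings}
Direct the Hasse diagram of a simplicial complex $\Delta$ from each simplex to its faces of codimension one. A matching $M$ of this graph is a \emph{Morse matching} if reversing its arcs creates no directed cycle. We write $c(M)$ for the number of unmatched simplexes, and $c(\Delta)$ for the minimum of $c(M)$. A complex is collapsible if and only if $c(\Delta)=1$.

\problem{Morse Matching}{A simplicial complex $\Delta$.}{An integer $k\ge0$.}{Is $c(\Delta)\le k$?}

\noindent
When we restrict a problem to a given manifold, the input is promised to triangulate that manifold.

\paragraph*{Generating sets}
A set of edges is \emph{closed} if no triangle has exactly one side outside the set. Let $\cl{Z}$ be the smallest closed set containing $Z$. It arises from $Z$ by repeatedly adding the third side of a triangle of which two sides are present. We say that $Z$ \emph{generates} $\T$ if $\cl{Z}=E(\T)$. This process is dual to the one used for erasability in~\cite{BLPS}, and is a form of weak saturation; compare~\cite{TT}. For $F\subseteq E(\T)$ we define the \emph{deficiency}
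\[
\delta(\T,F)=\min\{|Z| : F\subseteq Z,\ Z\text{ generates }\T\}-|V(\T)|+1,
\qquad \delta(\T)=\delta(\T,\emptyset).
\]
Adding a third side never joins two connected components. Hence $\delta(\T,F)\ge0$, with equality if and only if $F$ lies in a generating spanning tree. The next lemma restates the spanning tree argument of~\cite{JP,BLPS}. Appendix~\ref{app:morse} contains a proof.

\begin{lemma}\label{lem:morse}
If $\T$ is simplicial, then $c(\T)=2+2\delta(\T)$. Any given tetrahedron is the only critical tetrahedron of some optimal matching.
\end{lemma}

In particular, let $\T$ be a simplicial $3$-sphere and $t$ any tetrahedron. Then $\delta(\T)=0$ if and only if the ball $\T\setminus t$ is collapsible. By~\cite{BZ}, this holds if and only if $\T$ is locally constructible.

The deficiency is well behaved under subdivisions and sums, as we prove in Appendix~\ref{app:ops}.

\begin{lemma}\label{lem:ops}\leavevmode
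\begin{enumerate}
\item[(a)] Let $\T'$ be the stellar subdivision of a simplicial triangulation $\T$ at a face $\sigma$ of positive dimension. Let $p$ be the new vertex and $u$ a vertex of $\sigma$. Then $\delta(\T',\{up\})\ge\delta(\T)$. If $\sigma$ is a tetrahedron, then $\delta(\T',F\cup\{up\})=\delta(\T,F)$ for all $F\subseteq E(\T)$.
\item[(b)] Let $\T'$ be the barycentric subdivision of a generalized triangulation $\T$. Given $F$, we can compute $F'$ with $\delta(\T',F')=\delta(\T,F)$.
\item[(c)] Let $\T_1,\T_2$ be simplicial, with edge sets $F_1,F_2$ and a chosen tetrahedron in each. Replacing these two tetrahedra by $18$ new ones, we can compute a simplicial triangulation $\T$ of a connected sum, and a set $F$, with $\delta(\T,F)=\delta(\T_1,F_1)+\delta(\T_2,F_2)$.
\end{enumerate}
The computations take polynomial time.
\end{lemma}

\paragraph*{Treewidth and pathwidth}
We write $\tw(G)\le\pw(G)$ for the treewidth and pathwidth of $G$. See~\cite{Cygan} for these notions and for ETH. The spine of $\T$ has treewidth at most $10\,\tw(\Gamma(\T))+9$~\cite{BLPS}. Our constructions are local in the following sense.

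\begin{lemma}\label{lem:width}
Let $G$ have maximum degree at most $4$. Let $\psi$ map the nodes of $G'$ to those of $G$, with fibers of size at most $r$, sending adjacent nodes to nodes at distance at most $r$. Then $\pw(G')=O_r(\pw(G)+1)$.
\end{lemma}

\begin{proof}
Take a path decomposition of $G$, and put $x$ into every bag that meets the ball of radius $r$ about $\psi(x)$. These bags form an interval because the ball is connected. A bag containing $\psi(x)$ receives $x$ and all its neighbors. Each node of an old bag accounts for $O_r(1)$ new nodes.
\end{proof}

\section{NP-completeness of the Morse matching problem on $3$-manifolds}

We reduce from the following problem.

\problem{$k\times k$ Clique}{A graph with node set $\{1,\dots,k\}^2$.}{The integer $k\ge2$.}{Is there a clique of the form $\{(1,a_1),\dots,(k,a_k)\}$?}

\begin{theorem}[\cite{LMS}]\label{thm:lms}
Under ETH, \textsc{$k\times k$ Clique} cannot be solved in time $2^{o(k\log k)}$.
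\end{theorem}

The problem is also NP-hard. To look for an $s$-clique in a graph $H$ on $\{1,\dots,k\}$, join $(i,a)$ to $(j,b)$ for $i\ne j$ whenever $ab$ is an arc of $H$ or $\max(i,j)>s$.

We first show that computing $\delta(\T,F)$ reduces to computing $\delta(\T)$. We then encode \textsc{$k\times k$ Clique} in a circuit, and the circuit in a pair $(\T,F)$.

\subsection{Prescribing edges}

\begin{lemma}\label{lem:seed}
There is a simplicial $3$-sphere $\Sp_0$ with an edge $f$ such that $\delta(\Sp_0)=0$ and $\delta(\Sp_0,\{f\})\ge1$.
\end{lemma}

\begin{proof}
Some simplicial $3$-sphere is not locally constructible~\cite{BZ}; an example with $18$ vertices is given in~\cite{BL}. Its deficiency is positive. Every PL sphere has an iterated barycentric subdivision isomorphic to the boundary of a polytope~\cite{AI}. Such a subdivision is shellable~\cite{BM}, hence locally constructible~\cite{BZ}, and so has deficiency zero.

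A barycentric subdivision is a sequence of stellar subdivisions. Thus some single stellar subdivision turns a sphere of positive deficiency into a sphere $\Sp_0$ of deficiency zero. Take $f=up$ as in Lemma~\ref{lem:ops}(a).
\end{proof}

We fix $\Sp_0$ and $f$ once and for all, so the following gadgets have constant size.

\begin{definition}[Gadgets for prescribing an edge]
To \emph{mark} an edge $uv$ of a simplicial triangulation, stellarly subdivide a tetrahedron $uvab$ with a new vertex $p$, and then $uvap$ with a new vertex $p'$. We call $uvpp'$ the \emph{marked tetrahedron} and $\{uv,up,up'\}$ its \emph{claw}. The claw generates all six edges of the marked tetrahedron.

The ball $W$ is obtained from $\Sp_0$ by marking $f$ and deleting the marked tetrahedron. It has $m=|V(\Sp_0)|-2$ interior vertices.

The \emph{forcing gadget} $K$ is obtained from a tetrahedron $v_0v_1v_2v_3$, stellarly subdivided with center $z$. For each $i$ modulo $4$, replace the small tetrahedron which omits $v_{i+1}$ by a copy of $W$, with $f$ placed on the edge $zv_i$. The ball $K$ has $4m+1$ interior vertices, and its boundary is that of a tetrahedron.
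\end{definition}

The next lemma says that $K$ needs three more interior edges than it has interior vertices, and that in return these edges generate its boundary. This is a quantitative relative of the known collapsible balls which are not locally constructible~\cite{LM,BZ}.

\begin{lemma}\label{lem:gadget}
Suppose that $K$ replaces a tetrahedron of a simplicial triangulation.
\begin{enumerate}
\item[(i)] Every generating set of the result contains at least $4m+4$ interior edges of $K$.
\item[(ii)] Some set of $4m+4$ interior edges of $K$ generates all edges of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $Z_W$ be the part of a generating set that is interior to one copy of $W$. No triangle outside the copy contains one of its interior edges. Hence $Z_W$ together with the claw generates $W$, and therefore the marked sphere, which has the same edges and triangles. That sphere has $m+4$ vertices, and by Lemmas~\ref{lem:ops}(a) and~\ref{lem:seed} its claw lies in no generating tree. So $|Z_W|+3\ge m+4$. Now add over the four copies.

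(ii) Let $T$ be a generating tree of $\Sp_0$. It has $m+1$ edges. It avoids $f$, which is the only edge of $\Sp_0$ on the boundary of $W$. All triangles of $\Sp_0$ lie in $W$, so $T$ generates all edges of $\Sp_0$ inside $W$, including $f$. The four copies of $T$ therefore generate the edges $zv_i$, and then the edges $v_iv_j$. At this point each copy of $W$ has its boundary edges and the edges of $\Sp_0$. Its remaining edges are generated by triangles containing $up$ or $up'$.
\end{proof}

\begin{theorem}\label{thm:force}
Given a simplicial triangulation $\T$ and $F\subseteq E(\T)$, we can compute in polynomial time a simplicial triangulation $\T^F$ of the same manifold with $\delta(\T^F)=\delta(\T,F)$. It is obtained by retriangulating the interior of each tetrahedron with $O(1)$ tetrahedra.
\end{theorem}

\begin{proof}
Mark the edges of $F$ one after another. A marked tetrahedron contains only one edge of $\T$, so later markings leave it intact. At most six markings take place inside any original tetrahedron. Let $\T_1$ be the result, and let $F_1$ be the union of the $|F|$ claws, which are pairwise disjoint. Lemma~\ref{lem:ops}(a) gives $\delta(\T_1,F_1)=\delta(\T,F)$. Replace each marked tetrahedron by $K$ to obtain $\T^F$. This adds $q=(4m+1)|F|$ vertices and keeps every triangle of $\T_1$.

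Suppose that $Z_1\supseteq F_1$ generates $\T_1$. Replacing each claw by the set from Lemma~\ref{lem:gadget}(ii) gives a generating set of $\T^F$ of size $|Z_1|+q$.

Conversely, let $Z$ generate $\T^F$, and put $Z_1=(Z\cap E(\T_1))\cup F_1$. By Lemma~\ref{lem:gadget}(i), $|Z_1|\le|Z|-q$. The closure of $Z_1$ in $\T_1$ contains the boundary edges of all gadgets. Adding all their interior edges thus gives a closed set of $\T^F$ which contains $Z$. This set is $E(\T^F)$, so $Z_1$ generates $\T_1$.
\end{proof}

\subsection{Circuits with switches}

\begin{definition}[Circuit]
A \emph{circuit} is a connected directed graph without loops, in which directed cycles are allowed. Its arcs are called \emph{wires}, and one of them is the \emph{accepting wire}. Wires are off until one of the following rules turns them on, and then they stay on. There are four kinds of nodes.
\begin{enumerate}
\item An \emph{AND gate} has at most two inputs, one or two outputs, and at most three wires in total. Its outputs turn on once all its inputs are on. With one input and one output, it is called a \emph{relay}.
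\item An \emph{OR gate} has two inputs and one output, which turns on once either input is on.
\item A \emph{switch} has one input and two outputs. One output, \emph{selected} in advance, is on from the start. The other turns on once the input is on.
\item A \emph{junction} has inputs $x,y$ and outputs $x',y'$. The wire $x'$ turns on once $x$ is on, and $y'$ turns on once both $x$ and $y$ are on.
\end{enumerate}
The circuit is \emph{good} if some selection turns all wires on, and \emph{bad} if no selection turns the accepting wire on. It is \emph{plane} if it is embedded in the $2$-sphere with $x$ opposite $x'$ at each junction.
\end{definition}

Junctions are imperfect crossings, of the kind that a Heegaard diagram provides. We use switches in the manner of the variable gadgets of~\cite{MF,Tancer}: the second output is released only after a formula has been checked.

\begin{lemma}\label{lem:circuit}
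From an instance of \textsc{$k\times k$ Clique} we can compute in polynomial time a plane circuit of pathwidth $O(k)$, which is good for a yes-instance and bad for a no-instance.
\end{lemma}

The proof is given in Appendix~\ref{app:circuit}. The clique is encoded by the order in which $2k-1$ wires turn on.

\subsection{From circuits to Heegaard diagrams}\label{sec:heegaard}

Let $\Sigma$ be a Heegaard surface of a closed $3$-manifold. Suppose that disjoint \emph{red} curves on $\Sigma$ bound disjoint disks which cut one handlebody into balls, and that disjoint \emph{blue} curves do the same for the other handlebody. Assume that the two families are transverse, that every curve meets the other family, and that the \emph{regions} into which the curves cut $\Sigma$ are open disks. The crossings cut the curves into \emph{arcs}. A \emph{red piece} is a component of the complement of the red curves in $\Sigma$, and \emph{blue pieces} are defined likewise.

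The union of $\Sigma$ and all the disks is a special polyhedron whose complement consists of open balls. It is therefore dual to a generalized triangulation of the manifold~\cite[Section~1.1]{Matveev}, with the following faces.
\begin{itemize}
\item There is a vertex for each red piece and each blue piece.
\item There is an edge for each curve, joining the pieces of that color on its two sides. There is also an edge for each region, joining the red and the blue piece which contain it.
\item There is a triangle for each arc. Its sides are the curve containing the arc and the regions on the two sides of the arc.
\item There is a tetrahedron for each crossing. The dual graph is the graph of crossings and arcs.
\end{itemize}
We identify curves and regions with the corresponding edges.

\begin{definition}[Diagram of a plane circuit]\label{def:diagram}
First subdivide every wire by two relays, and let the middle third of the accepting wire be accepting. Then delete every junction, and regard $xx'$ and $yy'$ as two crossing wires, called \emph{early} and \emph{late} respectively. Now only wires between relays are crossed, each at most once, and two crossing wires have four distinct ends. The accepting wire is uncrossed.

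\emph{Nodes.} For each node take a torus. Draw two parallel red meridians if the node is a switch, and one otherwise. Draw two parallel thin annuli along the longitude if the node is an OR gate, and one otherwise. These annuli are the \emph{bands}, and their boundary curves are blue. The curves cut the torus into quadrilaterals. Remove a small disk from a quadrilateral outside the bands, remove a small disk around the node from the sphere, and glue the two boundary circles. Doing this for all nodes gives the surface $\Sigma$.

Extend the outputs of the node to distinct red sides of the quadrilateral, and the inputs to distinct blue sides. A node has at most three wires, so after reflecting the gluing if necessary, the extensions can be made disjoint, with distinct endpoints. The two outputs of a switch reach different red curves, and the two inputs of an OR gate reach different bands.

\emph{Wires.} Each wire now runs from a red curve to a band. Choose a meeting point on it, which comes after the crossing on an early wire and before the crossing on a late wire. Push a thin finger of the whole band backwards along the wire up to the meeting point. Push a thinner finger of the red curve forwards along the wire until it has just passed through the band. The bigon which it forms beyond the band is the \emph{tip} of the wire. Where two wires cross, the red finger of the early wire runs across the band finger of the late wire.
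\end{definition}

The idea is that a band is crossed once by each red curve of its own node, but at least twice by every red curve that reaches it along a wire. The regions in the band can therefore generate the outputs from the inputs, but never an input from the outputs.

\begin{lemma}\label{lem:diagram}
The diagram of a plane circuit $Q$ defines a generalized triangulation $\Sp$ of the $3$-sphere with $\pw(\Gamma(\Sp))=O(\pw(Q))$. We can compute in polynomial time $\Sp$ and a set $F$ of edges such that $\delta(\Sp,F)=0$ if $Q$ is good, and $\delta(\Sp,F)\ge1$ if $Q$ is bad.
\end{lemma}

The proof is given in Appendix~\ref{app:diagram}.

\subsection{The reduction and its consequences}

For a closed connected $3$-manifold $N$, let $\mu(N)$ be the minimum of $c(\T)$ over its simplicial triangulations. Thus $\mu(S^3)=2$.

\begin{theorem}\label{thm:main}
Fix a closed connected $3$-manifold $N$ and $0<\varepsilon<1$. From an instance of \textsc{$k\times k$ Clique} we can compute in polynomial time a simplicial triangulation $\T$ of $N$, with $n$ tetrahedra and $\pw(\Gamma(\T))=O(k)$, such that
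\[
c(\T)=\mu(N)\ \text{ for a yes-instance},\qquad
c(\T)>\mu(N)\,n^{1-\varepsilon}\ \text{ for a no-instance}.
\]
\end{theorem}

\begin{proof}
Apply Lemmas~\ref{lem:circuit} and~\ref{lem:diagram}, and then Lemma~\ref{lem:ops}(b) twice. This gives a simplicial $3$-sphere $\Sp$ with $n_0=k^{O(1)}$ tetrahedra and a set $F$, such that $\delta(\Sp,F)=0$ exactly for yes-instances. By Lemma~\ref{lem:width}, its dual graph has pathwidth $O(k)$.

Fix a triangulation $\T_0$ of $N$ with $c(\T_0)=\mu(N)$. Use Lemma~\ref{lem:ops}(c) to join $\T_0$, with no prescribed edges, and $r$ copies of $(\Sp,F)$ in a chain, choosing different original tetrahedra for different sums. The pathwidth remains $O(k)$: concatenate the path decompositions, and add the $18$ tetrahedra of each sum to all bags of the two summands involved. Finally apply Theorem~\ref{thm:force}. By Lemmas~\ref{lem:morse} and~\ref{lem:width}, the resulting triangulation $\T$ of $N$ satisfies $\pw(\Gamma(\T))=O(k)$ and
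\[
c(\T)=\mu(N)+2r\,\delta(\Sp,F).
\]
It has $n\le\kappa n_0r$ tetrahedra, for an integer $\kappa$ depending only on $N$. Taking $r=(\mu(N)\kappa n_0)^{\lceil1/\varepsilon\rceil}$ gives $\mu(N)\,n^{1-\varepsilon}\le\mu(N)\kappa n_0\,r^{1-\varepsilon}\le r$, and the claim follows.
\end{proof}

A Morse matching can be verified in polynomial time. Together with Theorem~\ref{thm:lms} and the remark after Lemma~\ref{lem:morse}, we obtain the following.

\begin{corollary}\label{cor:main}
On simplicial triangulations $\T$ of any fixed closed connected $3$-manifold $N$, and for any $0<\varepsilon<1$:
\begin{enumerate}
\item[(i)] \textsc{Morse Matching} is NP-complete for the constant parameter value $\mu(N)$;
\item[(ii)] it is NP-hard to approximate $c(\T)$ within a factor $n^{1-\varepsilon}$;
\item[(iii)] under ETH, no such approximation can be computed in time $2^{o(w\log w)}n^{O(1)}$. Here $w$ may be the pathwidth or treewidth of the dual graph, or the treewidth of the spine.
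\end{enumerate}
\end{corollary}

\begin{corollary}
It is NP-complete to decide whether a simplicial $3$-ball is collapsible, and whether a simplicial $3$-sphere is locally constructible.
\end{corollary}

\section{Optimal dependence on the treewidth}

A matching $M$ of a simple graph is \emph{alternating cycle-free} if no simple cycle alternates between arcs in $M$ and arcs outside $M$. By the proof of Lemma~\ref{lem:morse}, the largest such matching in the spine of $\T$ has size $|E(\T)|-|V(\T)|+1-\delta(\T)$. So the bound in the following theorem matches Corollary~\ref{cor:main}(iii), and its exponent is optimal under ETH.

\begin{theorem}\label{thm:algo}
For any simple graph $G$ with $n$ nodes and treewidth $w$, the maximum size of an alternating cycle-free matching can be computed in time $2^{O(w\log w)}n$.
\end{theorem}

For bipartite graphs this is due to Philip and V{\aa}gset~\cite{PV}, who certify a matching by a linear order and store only the restriction of the order to a bag. We follow the same plan, with rooted trees in place of linear orders.

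\subsection{Certificates for alternating cycle-free matchings}

We call the nodes of a rooted tree $R$ its \emph{points}. We write $a<b$ if $a$ is a proper ancestor of $b$, and $a\wedge b$ for the lowest common ancestor, or \emph{meet}.

\begin{definition}[Certificate]
Let $U$ be a set of nodes of $G$ and $M$ a matching of $G[U]$. A \emph{certificate} for $(U,M)$ is a rooted tree $R$ with points $p(u)<d(u)$ for all $u\in U$, subject to three conditions. Let $B(u)=\{a: a\wedge d(u)>p(u)\}$ be the branch below $p(u)$ which contains $d(u)$.
\begin{enumerate}
\item[(C1)] If $uv\in M$, then $p(u)=p(v)=d(u)\wedge d(v)$. We say that $uv$ \emph{occupies} this point.
\item[(C2)] If $uv$ is any other arc of $G[U]$, then $p(v)\in B(u)$ or $p(u)\in B(v)$.
\item[(C3)] Distinct arcs of $M$ occupy distinct points.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:cert}
Let $U$ be the set of nodes covered by $M$. Then $M$ is alternating cycle-free if and only if $(U,M)$ has a certificate.
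\end{lemma}

\begin{proof}
Let $M$ be alternating cycle-free. If $M$ is empty, a single point is a certificate. Otherwise $M$ is the only perfect matching of $G[U]$, and by Kotzig's theorem~\cite{Kotzig} a non-empty unique perfect matching contains a bridge $uv$. Split $U$ into $U_1\ni u$ and $U_2\ni v$ so that $uv$ is the only arc between them. By induction, the restrictions of $M$ to $U_1\setminus\{u\}$ and $U_2\setminus\{v\}$ have certificates. Call their roots $d(u)$ and $d(v)$, and make them the children of a new root $p(u)=p(v)$. This is a certificate.

Conversely, suppose that there are both a certificate and an alternating cycle. Choose $uv\in M$ on the cycle with $p(u)$ of least depth, and walk around the cycle from $u$ to $v$, avoiding the arc $uv$. We claim that $p(y)\in B(u)$ for every node $y$ after $u$. For $y=v$ this is a contradiction.

For the first node the claim follows from (C2) and the choice of $uv$. Arcs of $M$ do not change $p$. Consider a step $xy\notin M$ with $p(x)\in B(u)$. If $p(y)\in B(x)$, then $p(y)\in B(u)$. Otherwise $p(x)\in B(y)$, and so $p(u)\le p(y)<p(x)$ by the choice of $uv$. If $p(y)=p(u)$, then $y=v$ by (C3), which is impossible because $B(u)$ and $B(v)$ are disjoint by (C1). Hence $p(y)\in B(u)$.
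\end{proof}

\subsection{The algorithm}

A tree decomposition of width at most $2w+1$ can be found in time $2^{O(w)}n$~\cite{Korhonen}. We turn it into a nice decomposition with $w^{O(1)}n$ bags, in which the root and leaf bags are empty and every arc is introduced at exactly one \emph{arc bag}~\cite[Chapter~7]{Cygan}. Let $G_i$ consist of the nodes and arcs introduced at or below the bag $X_i$.

\paragraph*{States}
A \emph{partial solution} at $X_i$ consists of a set $U$ of nodes of $G_i$, a matching $M$ of $G_i[U]$ which covers $U\setminus X_i$, and a certificate $R$ for $(U,M)$ in $G_i$. Its \emph{trace} consists of the root of $R$, the points $p(u),d(u)$ with $u\in U\cap X_i$, and all their meets. We regard the trace as a rooted tree under the ancestor order, labelled by $p$ and $d$, up to isomorphism.

A \emph{state} $s=(U_0,Y,R_0,L)$ consists of sets $Y\subseteq U_0\subseteq X_i$, a rooted tree $R_0$ with labels $p(u)<d(u)$ for $u\in U_0$, and a set $L$ of \emph{reserved} points of $R_0$. Every point of $R_0$ must be the root or a meet of labelled points. A partial solution \emph{fits} $s$ if $U\cap X_i=U_0$, the nodes of $X_i$ covered by $M$ are exactly $Y$, the trace is $R_0$, and every occupied point of the trace is reserved. Let $\tau_i(s)$ be the largest $|M|$ among partial solutions which fit $s$, or $-\infty$ if there are none. States restrict to smaller bags in the obvious way.

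\paragraph*{Recurrences}
At a leaf bag, $\tau_i(s)=0$. For the other bags, let $X_j$ be the child, and $X_l$ the second child if there is one. An empty maximum is $-\infty$.
\begin{itemize}
\item \emph{Introduce bag for a node $x$.} If $x\in Y$, then $\tau_i(s)=-\infty$. Otherwise $\tau_i(s)=\tau_j(s|_{X_j})$.
\item \emph{Forget bag for $x$.} Take the maximum of $\tau_j(s')$ over the states $s'$ which restrict to $s$ and satisfy $x\notin U_0'\setminus Y'$.
\item \emph{Arc bag for $xy$.} If $\{x,y\}\not\subseteq U_0$, then $\tau_i(s)=\tau_j(s)$. Otherwise take the maximum over two options. The value $\tau_j(s)$ is allowed if $xy$ satisfies the condition in (C2) in $R_0$. The value $1+\tau_j(U_0,Y\setminus\{x,y\},R_0,L\setminus\{p(x)\})$ is allowed if $xy$ satisfies the condition in (C1), and $x,y\in Y$, and $p(x)\in L$.
\item \emph{Join bag.} Take the maximum of $\tau_j(U_0,Y',R_0,L')+\tau_l(U_0,Y'',R_0,L'')$ over all partitions $Y=Y'\sqcup Y''$ and $L=L'\sqcup L''$.
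\end{itemize}
By Lemma~\ref{lem:cert}, the answer is the largest value at the root bag.

\paragraph*{Running time}
The tree $R_0$ has $O(w)$ points and labels, so each bag has $2^{O(w\log w)}$ states. Each recurrence can be evaluated by examining pairs or triples of states. The total time is $2^{O(w\log w)}n$.

\subsection{Correctness of the algorithm}

Conditions (C1) and (C2) for an arc inside a bag can be read off from the trace. Hence a partial solution which fits $s$ restricts to partial solutions at the children which fit states allowed by the recurrence. At a forget bag, we reserve all additional points of the larger trace. At a join bag, (C3) allows us to split $L$ between the children. This proves that $\tau_i(s)$ is at most the stated value.

For the converse we need to glue trees. Suppose that $R_0$ is a subset of two rooted trees $R'$ and $R''$ which contains their roots, is closed under meets, and inherits the same order from both. Each of the two trees then arises from $R_0$ by subdividing arcs and attaching pendant subtrees. Perform both sets of operations, placing the subdivision points of $R'$ before those of $R''$ on each arc. In the resulting tree, $R'$ and $R''$ keep their meets and have only $R_0$ in common.

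At an introduce bag, glue the certificate of the child to $R_0$ along the smaller trace. The new points are unoccupied and $x$ has no arcs yet, so the result fits $s$. At a join bag, glue the two certificates along $R_0$. Conditions (C1) and (C2) persist. The union of the matchings is a matching since $Y'\cap Y''=\emptyset$, and (C3) holds since $L'\cap L''=\emptyset$. At forget bags and arc bags we keep the certificate. If $xy$ is added to the matching, then $p(x)$ was unreserved at the child, so (C3) persists. This proves Theorem~\ref{thm:algo}. \qed

\appendix
\bigskip
\noindent{\LARGE\bf Appendix}

\section{Proof of Lemma~\ref{lem:morse}}\label{app:morse}

Let $M$ be a Morse matching with $c_i$ critical $i$-simplexes, and let $Z$ be the set of edges not matched with triangles. An edge outside $\cl{Z}$ is matched with a triangle, which must contain another edge outside $\cl{Z}$. Repeating this step would give a directed cycle, so $Z$ generates. Since $|Z|=c_1+|V(\T)|-c_0$, we get $c_1\ge\delta(\T)+c_0-1$. The Morse inequalities modulo $2$ give $c_0,c_3\ge1$, and the Euler characteristic is zero. Hence $c(M)=2(c_1+c_3)\ge2+2\delta(\T)$.

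Conversely, let $Z$ be a smallest generating set. Let $e_1,e_2,\dots$ be the other edges in the order in which they are generated, by triangles $t_1,t_2,\dots$. No non-empty set of the $t_j$ is a cycle modulo $2$, because its last member $t_j$ is the only one containing $e_j$. The triangles in a cut of the dual graph do form such a cycle. So the dual graph stays connected when the $t_j$ are deleted, and we can choose a spanning tree of what remains, rooted at the given tetrahedron. Choose also a rooted spanning tree of the $1$-skeleton inside $Z$.

Match $e_j$ with $t_j$. Match every non-root vertex with the edge to its parent, and every non-root tetrahedron with the triangle to its parent. A directed cycle would stay within two consecutive dimensions, where the two trees and the order of the $e_j$ exclude it. This Morse matching has $c_0=c_3=1$ and $c_1=\delta(\T)$, and hence $2+2\delta(\T)$ critical simplexes. \qed

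\section{Proof of Lemma~\ref{lem:ops}}\label{app:ops}

Call $\varphi\colon E(\T')\to E(\T)\cup\{*\}$ a \emph{projection} if its image contains $E(\T)$, and it sends the sides of each triangle either to the sides of a triangle or, up to order, to a triple $(e,e,*)$, where $e=*$ is allowed. A surjective simplicial map gives a projection, with collapsed edges sent to $*$.

Suppose that $F\subseteq\varphi(F')$, and that $\varphi$ sends $|V(\T')|-|V(\T)|$ edges of $F'$ to $*$. We claim that
\begin{equation}\label{eq:push}
\delta(\T',F')\ge\delta(\T,F).
\end{equation}
Indeed, let $Z'\supseteq F'$ generate $\T'$, and put $Z=\varphi(Z')\setminus\{*\}$. The set $\varphi^{-1}(\cl{Z}\cup\{*\})$ is closed and contains $Z'$, so it is $E(\T')$. Thus $Z\supseteq F$ generates $\T$, and $|Z|\le|Z'|-|V(\T')|+|V(\T)|$.

\paragraph*{Stellar subdivision}
Sending $p$ to $u$ defines a surjective simplicial map, so \eqref{eq:push} gives both lower bounds. If $\sigma$ is a tetrahedron, all triangles of $\T$ survive. A generating set of $\T$ together with $up$ then generates $\T'$, which gives equality.

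\paragraph*{Barycentric subdivision}
Choose a corner of every face of $\T$ of positive dimension. Let $F_0$ consist of the edges joining the barycenters of these faces to their chosen corners, so that $|F_0|=|V(\T')|-|V(\T)|$. For $e\in E(\T)$, let $\hat e$ be the half of $e$ which is not in $F_0$. Put $F'=F_0\cup\{\hat e:e\in F\}$.

In each tetrahedron before gluing, sending barycenters to chosen corners is a simplicial map. These maps respect the gluings. They define a projection which sends $F_0$ to $*$ and $\hat e$ to $e$, so \eqref{eq:push} applies.

Conversely, let $Z\supseteq F$ generate $\T$, and put $Z'=F_0\cup\{\hat e:e\in Z\}$. Consider a subdivided triangle with five of its six half-sides in $\cl{Z'}$. Starting from its spoke in $F_0$ we generate all six spokes, and then the last half-side. Hence $\{e:\hat e\in\cl{Z'}\}$ is closed, and so equals $E(\T)$. It follows that $\cl{Z'}$ contains all half-sides and all spokes of triangles. In each tetrahedron, the spoke in $F_0$ now generates all other spokes, since the subdivided boundary is connected. Thus $Z'$ generates $\T'$.

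\paragraph*{Connected sum}
Subdivide the chosen tetrahedron $uabc$ of $\T_i$ with a vertex $p$, then $uabp$ with $p'$, and then $uapp'$ with $p''$. Add $up,up',up''$ to $F_i$. By (a), the deficiency is unchanged. Delete the tetrahedron $upp'p''$ from both triangulations, glue the boundaries according to the labels, and put $F=F_1\cup F_2$.

Let $Z\supseteq F$ have restrictions $Z_1,Z_2$ to the two sides. Both closures $\cl{Z_i}$ contain the six common edges, so $\cl{Z}=\cl{Z_1}\cup\cl{Z_2}$. Thus $Z$ generates if and only if both $Z_i$ do. Among the common edges, a smallest admissible generating set of either side or of the sum contains just the three at $u$. The gluing therefore saves three edges and four vertices, and the deficiencies add. \qed

\section{Proof of Lemma~\ref{lem:circuit}}\label{app:circuit}

\paragraph*{Ordering constraints}
We first express the instance by constraints on a linear order, in the spirit of~\cite{Bonamy}. Take the set $P=\{p_1,\dots,p_k,q_1,\dots,q_{k-1}\}$ and the clauses $(q_a<q_{a+1})$. For each pair of non-adjacent nodes $(i,a),(j,b)$ with $i\ne j$, add the clause
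\[
(p_i<q_{a-1})\vee(q_a<p_i)\vee(p_j<q_{b-1})\vee(q_b<p_j),
\]
omitting the atoms which mention $q_0$ or $q_k$. The elements $q_a$ divide the order into $k$ slots, and placing $p_i$ in slot $a$ stands for choosing the node $(i,a)$. So some linear order of $P$ satisfies all clauses if and only if we have a yes-instance.

\paragraph*{The circuit}
For each occurrence $\ell$ of an atom take a switch with outputs $t_\ell$ and $f_\ell$. Use gates to compute
\[
x_v=\bigwedge_{\ell=(u<v)}(f_\ell\vee x_u)\quad(v\in P),
\qquad
\omega=\bigwedge_{v\in P}x_v\ \wedge\bigwedge_{\text{clauses }C}\ \bigvee_{\ell\in C}t_\ell .
\]
An empty conjunction is an AND gate without inputs. The output $\omega$ is the accepting wire, and it is then distributed to the inputs of all switches.

Given a satisfying order, select $t_\ell$ if $\ell$ is true and $f_\ell$ otherwise. By induction along the order, all $x_v$ turn on. Then $\omega$ turns on, then all switch outputs, and finally all wires. Conversely, suppose that $\omega$ turns on for some selection. Turn wires on one at a time, and stop at $\omega$. All $x_v$ are on by then, and we order $P$ by the times at which they turned on. Each clause contains an atom $\ell=(u<v)$ with $t_\ell$ on. No switch has received its input yet, so $f_\ell$ is off, and $x_u$ turned on before $x_v$. The order is therefore satisfying. Hence the circuit is good for a yes-instance and bad for a no-instance.

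List the nodes clause by clause, with $O(1)$ nodes per clause and $O(k)$ further nodes at the end. There are $O(k)$ long conjunctions and fan-outs. Realize each by a path of AND gates which visits the relevant clauses in order. Then every cut of the list is crossed by $O(k)$ wires.

\paragraph*{Removing crossings}
Draw the circuit from left to right, keeping the wires of the current cut in a vertical list. Before placing a node, bring its pending wires together by swapping neighbors in the list. Each swap is a crossing. With crossings regarded as nodes, the drawing has polynomial size and cutwidth $O(k)$, and hence pathwidth $O(k)$.

We replace the crossings one at a time by a plane gadget, as is usual for planar satisfiability~\cite{Lichtenstein}. Let $x$ enter at the upper left and $y$ at the lower left. Place a switch with outputs $a,\bar a$ above $x$, and a switch with outputs $b,\bar b$ below $y$. Lead a branch of $y$ across $x$ to the upper switch, and further to the right lead a branch of $x$ across $y$ to the lower switch. Both crossings are junctions at which the branch waits for the wire it crosses. So both switches have input $x\wedge y$. Continuing to the right, compute
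\[
z=(x\wedge a)\vee(y\wedge b),\qquad y'=z\wedge\bar a,\qquad x'=z\wedge\bar b .
\]
The wire $\bar a$ runs along the top and $\bar b$ along the bottom, so no further crossings occur. The wire $y'$ leaves at the upper right and $x'$ at the lower right.

As long as $x$ is off, only one of $b,\bar b$ is on, whereas $x'$ would need both. Thus $x'$ never turns on before $x$, and likewise $y'$ never turns on before $y$. So a bad circuit stays bad.

For a good circuit, fix a selection and a sequence in which all wires turn on. By symmetry, assume that $x$ precedes $y$, and select $a$ and $\bar b$. Then $x$ turns on $x'$, and once $y$ is on as well, the whole gadget turns on. So a good circuit stays good. By Lemma~\ref{lem:width}, the final plane circuit has pathwidth $O(k)$. \qed

\section{Proof of Lemma~\ref{lem:diagram}}\label{app:diagram}

\paragraph*{The triangulation}
Fingers of the same color are disjoint, so each family of curves has only been moved by an isotopy. Before that isotopy, the curves were parallel copies of those in the standard Heegaard diagram of $S^3$. Hence they describe $S^3$.

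The union of the curves is connected, because the circuit is, and the curves span $H_1(\Sigma)$. A simple closed curve inside a region has intersection number zero with all of them, so it separates $\Sigma$. By connectedness, one of its sides misses the diagram. That side contains no non-separating curve of $\Sigma$, so it is a disk. Thus all regions are disks, and Section~\ref{sec:heegaard} gives a triangulation $\Sp$ of $S^3$.

The diagram is assembled from pieces of constant size. Assign each crossing to the node on whose band it lies. In the subdivided circuit, with its junctions, this map has bounded fibers and sends adjacent crossings to nodes at distance at most $4$. Lemma~\ref{lem:width} gives the bound on the pathwidth.

\paragraph*{Bands and tiles}
A red curve whose finger crosses a band is a \emph{premise} of that band. It belongs to another node. A band is crossed once by each red curve of its own node, at least twice by each premise, and by nothing else. These red arcs cut the band into a cyclic sequence of regions, which we call \emph{tiles}. Say that a red curve is on if the wires leaving it are on. The rules of the circuit, including those of the junctions, then read as follows.
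\begin{enumerate}
\item[(R)] The selected curves are on. Once all premises of a band are on, all red curves of its node turn on.
\end{enumerate}
A band of an OR gate, or of a relay with an uncrossed input, has three tiles. Two of them are separated by the red curve of its own node. The third, the \emph{inner tile}, lies between the two arcs of the premise. It is the only tile adjacent to the tip of the input wire.

\paragraph*{The set $F$}
The red pieces are an annulus $v_g$ between the two red curves of each switch $g$, which includes the insides of their fingers, and one remaining piece $o$. The blue pieces are the bands, a \emph{gap} annulus between the two bands of each OR gate, and one remaining \emph{outer piece}. Let $F$ contain one region from each blue piece:
\begin{itemize}
\item in each band, a \emph{base tile} which lies in $o$ and is adjacent to a red curve of the band's own node;
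\item in each gap, the tip of the first input of the gate;
\item in the outer piece, the tip of the accepting wire.
\end{itemize}
These tips lie in $o$, because their wires come from relays. Hence $F$ is a star with center $o$ which spans all vertices of $\Sp$ except the $v_g$.

\paragraph*{Good circuits}
Take a selection which turns all wires on, and let $Z$ consist of $F$ and the selected curves. Then $|Z|=|V(\Sp)|-1$. Suppose that all premises of a band are in $\cl{Z}$. Then at most one red arc across the band belongs to a curve outside $\cl{Z}$. The triangles of the other arcs generate all tiles, starting from the base tile. The triangle of the last arc then generates its curve.

Thus $\cl{Z}$ obeys (R), and so it contains all red curves. Every blue piece is connected and contains a region of $F$, so all regions are generated. These generate the blue curves. Hence $\delta(\Sp,F)=0$.

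\paragraph*{Bad circuits}
Let $Z$ be any spanning tree containing $F$. We construct a closed set $C\supseteq Z$ which omits the red curve $\omega$ of the accepting wire. This proves $\delta(\Sp,F)\ge1$.

No edge joins two of the vertices $v_g$, so $Z\setminus F$ consists of one edge $z_g$ at each $v_g$. The outputs of $g$ are uncrossed and end at relays. Thus $v_g$ meets no gap, and there are three cases.
\begin{enumerate}
\item The edge $z_g$ is a red curve of $g$. We select this curve.
\item The edge $z_g$ is a tile. It is either the tile between the two red curves in the band of $g$, or the inner tile of one of the two relays. In both cases a single red arc of $g$ separates it from the base tile of its band. We select the curve containing this arc.
\item The edge $z_g$ is a region of the outer piece. We select nothing, and call $g$ \emph{dead}.
\end{enumerate}
Let $A$ be the set of red curves obtained from (R) when the rule is never applied at dead switches. All curves of $A$ are on for any completion of our selection. Since the circuit is bad, $\omega\notin A$.

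The gap of an OR gate has three regions: the tips $D_1,D_2$ of its two inputs, and the rest $D_0$. Write $x_1,x_2$ for the premises of the gate, $I_1,I_2$ for its inner tiles, $\beta_1,\beta_2$ for the blue curves bounding the gap, and $y$ for its own red curve. Let $C$ consist of
\begin{itemize}
\item the sets $F$ and $A$, and the regions $z_g$ of the dead switches;
\item every tile which can be reached within its band from the base tile by crossing only curves of $A$;
\item for each OR gate with $x_1\in A$, the edges $D_0,\beta_1,\beta_2$, and also $D_2$ if $x_2\in A$.
\end{itemize}
Our selection ensures that $Z\subseteq C$. It remains to check that no triangle has exactly one side outside $C$. Every arc crosses a band, or lies in or on the boundary of a gap, or lies in or on the boundary of the outer piece.

\emph{Arcs across a band.} Let the arc belong to the red curve $s$. If $s\in A$, the two adjacent tiles are both in $C$ or both outside. Suppose that $s\notin A$ and both tiles are in $C$. Then every other red arc across this band belongs to a curve of $A$. So $s$ crosses the band only once, and belongs to the band's own node. Moreover all premises are in $A$, and the node is not a dead switch, since both curves of a dead switch lie outside $A$. Now (R) gives $s\in A$, a contradiction.

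\emph{Arcs at a gap.} The triangles are $(y,D_0,D_0)$ and, for $i=1,2$,
\[
(x_i,D_i,D_0),\qquad(\beta_i,I_i,D_i),\qquad(\beta_i,J,D_0),
\]
where $J$ is one of the two tiles of the $i$th band adjacent to $y$. Note that $I_i\in C$ if and only if $x_i\in A$. If $x_1\notin A$, then $x_1,I_1,D_0,D_2,\beta_1,\beta_2$ are outside $C$, and every listed triangle has at least two sides outside $C$. If $x_1\in A$, then $y\in A$, and all listed edges are in $C$ except possibly $x_2,I_2,D_2$. These three are all in $C$ or all outside, and each listed triangle has none or two of them.

\emph{Arcs at the outer piece.} No blue curve bounding the outer piece is in $C$. So if no outer region adjacent to the arc is in $C$, the triangle has at least two sides outside $C$. The outer regions in $C$ are the tip of the accepting wire and the regions $z_g$ of dead switches.

The tip is a bigon. Its red arc belongs to $\omega\notin C$, and beyond this arc lies a different outer region in $o$, which is not in $C$. Beyond its blue arc lies an inner tile, which is not in $C$ because $\omega\notin A$.

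Finally let $g$ be dead. Each red arc of $z_g$ belongs to a curve of $g$, which is not in $C$. Beyond this arc lies an outer region in $o$. It is not the tip above, since $\omega$ belongs to a relay, and so it is not in $C$. Beyond each blue arc of $z_g$ lies a tile in $v_g$. This tile is enclosed between red arcs of $g$ and is not a base tile, so it is not in $C$.

In each of these cases two sides are outside $C$. Hence $C$ is closed. \qed

\begin{thebibliography}{99}\small

\bibitem{AI} K.~A. Adiprasito and I.~Izmestiev. Derived subdivisions make every PL sphere polytopal. \emph{Israel J. Math.} 208, 2015. arXiv:1311.2965.

\bibitem{BR1} U.~Bauer and A.~Rathod. Hardness of approximation for Morse matching. In \emph{Proc. SODA}, 2019. arXiv:1801.08380.

\bibitem{BR2} U.~Bauer and A.~Rathod. Parameterized inapproximability of Morse matching. arXiv:2109.04529.

\bibitem{BL} B.~Benedetti and F.~H. Lutz. Knots in collapsible and non-collapsible balls. \emph{Electron. J. Combin.} 20, 2013. arXiv:1303.2070.

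\bibitem{BZ} B.~Benedetti and G.~M. Ziegler. On locally constructible spheres and balls. \emph{Acta Math.} 206, 2011. arXiv:0902.0436.

\bibitem{Bonamy} M.~Bonamy, {\L}.~Kowalik, J.~Nederlof, M.~Pilipczuk, A.~Soca{\l}a and M.~Wrochna. On directed feedback vertex set parameterized by treewidth. In \emph{Proc. WG}, 2018.

\bibitem{BM} H.~Bruggesser and P.~Mani. Shellable decompositions of cells and spheres. \emph{Math. Scand.} 29, 1971.

\bibitem{BLPS} B.~A. Burton, T.~Lewiner, J.~Paix\~ao and J.~Spreer. Parameterized complexity of discrete Morse theory. \emph{ACM Trans. Math. Softw.} 42, 2016. arXiv:1303.7037.

\bibitem{CSZ} J.~Chaudhary, I.~Sau and M.~Zehavi. A parameterized perspective on uniquely restricted matchings. arXiv:2508.12004.

\bibitem{Cygan} M.~Cygan et al. \emph{Parameterized Algorithms}. Springer, 2015.

\bibitem{Forman} R.~Forman. Morse theory for cell complexes. \emph{Adv. Math.} 134, 1998.

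\bibitem{JP} M.~Joswig and M.~E. Pfetsch. Computing optimal Morse matchings. \emph{SIAM J. Discrete Math.} 20, 2006.

\bibitem{Korhonen} T.~Korhonen. A single-exponential time 2-approximation algorithm for treewidth. In \emph{Proc. FOCS}, 2021.

\bibitem{Kotzig} A.~Kotzig. On the theory of finite graphs with a linear factor II. \emph{Mat.-Fyz. \v{C}asopis} 9, 1959.

\bibitem{LLT} T.~Lewiner, H.~Lopes and G.~Tavares. Optimal discrete Morse functions for 2-manifolds. \emph{Comput. Geom.} 26, 2003.

\bibitem{Lichtenstein} D.~Lichtenstein. Planar formulae and their uses. \emph{SIAM J. Comput.} 11, 1982.

\bibitem{LM} W.~B.~R. Lickorish and J.~M. Martin. Triangulations of the 3-ball with knotted spanning 1-simplexes and collapsible $r$th derived subdivisions. \emph{Trans. Amer. Math. Soc.} 137, 1969.

\bibitem{LMS} D.~Lokshtanov, D.~Marx and S.~Saurabh. Slightly superexponential parameterized problems. \emph{SIAM J. Comput.} 47, 2018.

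\bibitem{MF} R.~Malgouyres and A.~R. Franc\'es. Determining whether a simplicial 3-complex collapses to a 1-complex is NP-complete. In \emph{Proc. DGCI}, 2008.

\bibitem{Matveev} S.~Matveev. \emph{Algorithmic Topology and Classification of 3-Manifolds}. Springer, 2nd edition, 2007.

\bibitem{PT} P.~Pat\'ak and M.~Tancer. Shellability is hard even for balls. arXiv:2211.07978.

\bibitem{PV} G.~Philip and E.~R. V{\aa}gset. ETH-tight complexity of optimal Morse matching on bounded-treewidth complexes. In \emph{Proc. SoCG}, 2026. arXiv:2603.05406.

\bibitem{Tancer} M.~Tancer. Recognition of collapsible complexes is NP-complete. \emph{Discrete Comput. Geom.} 55, 2016.

\bibitem{TT} M.~Tancer and M.~Tyomkyn. A note on the computational complexity of weak saturation. arXiv:2501.12096.

\end{thebibliography}

\end{document}
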